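\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title{The set $A/(A+1)$ beyond the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for every large finite set $A$ of complex numbers, the set $\{a/(b+1):a,b\in A\}$ has at least $|A|^{3/2+c}$ elements. The previous exponent was $49/38-o(1)$.

Along the way we show that $|A/B||(A+1)/(B+1)|$ is at least a constant multiple of $n^3$ whenever $|A|=|B|=n$. This is optimal up to the constant. We also show that it improves by a power of $n$ unless one of the two factors is $n^{2-o(1)}$.
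\end{abstract}

\section{Introduction}

We write $Y=O(X)$, $Y\ll X$ or $X\gg Y$ if $|Y|\leq CX$, where $C$ is absolute unless a subscript says otherwise. The ratio set $A/B$ consists of all $a/b$ with $a\in A$ and $b\in B\setminus\{0\}$.

The sum-product problem asks how small $A+A$ and $AA$ can be at the same time. For real sets, Solymosi \cite{solymosi} showed that one of them has size at least $|A|^{4/3-o(1)}$, and a series of refinements has brought the exponent to about $1.3388$ \cite{JS}. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently showed that the true real exponent is less than $2$.

A closely related principle is that an additive shift destroys multiplicative structure. It predicts that $x(y+1)$ and $x/(y+1)$ are two-variable expanders in the sense of Bourgain \cite{bourgain}. For real sets, Garaev and Shen \cite{GS} proved $|A(A+1)|\gg|A|^{5/4}$, and Jones and Roche-Newton \cite{JRN} raised the exponent to $24/19-o(1)$. The quotient was studied in finite fields by Hart, Li and Shen \cite{HLS}. The best bounds in the literature appear to be
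\begin{align}
|A(A+1)|&\geq |A|^{49/38-o(1)},\label{eq:old1}\\
|A/(A+1)|&\geq |A|^{49/38-o(1)}.\label{eq:old2}
\end{align}
Over the reals this exponent is due to Stevens and Warren \cite{SW}. Zhi \cite{zhi} obtained it in all fields of zero or large characteristic, using the incidence theorem of Lewko \cite{lewko}. In the other direction, Roche-Newton, Schildkraut and Warren \cite{RSW} found real sets with $|A(A+1)|\leq|A|^{2-c}$.

Our main result takes (\ref{eq:old2}) past the exponent $3/2$.

\begin{theorem}\label{theorem:main}
There is an absolute constant $c>0$ such that every finite $A\subset\mathbb C$ with $|A|\geq2$ satisfies $|A/(A+1)|\gg|A|^{3/2+c}$.
\end{theorem}

It comes from an optimal inequality between a ratio set and its shift, together with a stability statement.

\begin{theorem}\label{theorem:sharp}
If $A,B\subset\mathbb C$ and $|A|=|B|=n\geq2$, then
$$|A/B|\,|(A+1)/(B+1)|\gg n^3.$$
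\end{theorem}

\begin{theorem}\label{theorem:stable}
For every $\alpha>0$ there is $c(\alpha)>0$ with the following property. If in Theorem \ref{theorem:sharp} both ratio sets have size at most $n^{2-\alpha}$, then
$$|A/B|\,|(A+1)/(B+1)|\gg_\alpha n^{3+c(\alpha)}.$$
\end{theorem}

Theorem \ref{theorem:sharp} is best possible, since for $A=B=\{2,4,\ldots,2^n\}$ the left side is less than $2n^3$. Theorem \ref{theorem:main} follows from Theorem \ref{theorem:stable} with $\alpha=1/4$ and $B=-1-A$, because both ratio sets then have size $|A/(A+1)|+O(1)$.

Ruzsa's triangle inequality gives $|(A+1)/(A+1)|\ll|A(A+1)|^2/|A|$. Taking $B=A$ in Theorems \ref{theorem:sharp} and \ref{theorem:stable} therefore yields an estimate of Solymosi's type for shifted products.

\begin{corollary}
There is an absolute constant $c>0$ such that every finite $A\subset\mathbb C$ with $|A|\geq2$ satisfies
$$|A(A+1)|^2|A/A|\gg|A|^4\quad\text{and}\quad\max\{|A(A+1)|,|A/A|\}\gg|A|^{4/3+c}.$$
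\end{corollary}

We do not improve (\ref{eq:old1}) itself, we prove nothing in finite fields, and we have not computed $c$.

The proofs start from the observation that the three quantities
$$\frac ab-1,\qquad\frac{a+1}{b+1}-1,\qquad\frac{a(b+1)}{b(a+1)}-1$$
all have numerator $a-b$. A similar cancellation is used in \cite{JRN} to bound partial difference sets. We use it arithmetically: both ratios remember the primes which divide $a-b$ but divide few other differences. If the ratio sets are small, then many pairs share these primes, and this conflicts with the product formula.

Passing to a number field and combining the product formula with a variance estimate is the approach of OpenAI's work on pinned distances \cite{openai}. The underlying positivity argument goes back to Mumford \cite{mumford}, to Gallagher's larger sieve \cite{gallagher} and to the Johnson bound for codes. Our entropy lemma is in the spirit of Kaimanovich and Vershik \cite{KV}, and our last step follows Elekes's treatment of rich lines in grids \cite{elekes}.

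Section \ref{section:heights} constructs the distance function used throughout. Theorem \ref{theorem:sharp} is proved in Section \ref{section:sharp}, and Theorem \ref{theorem:stable} in Section \ref{section:stable}.

\section{Heights and the ratio graph}\label{section:heights}

\subsection{Standard results}

At each place $v$ of a number field $\mathbb K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value. We write $\int\cdot\,dv$ for the sum over places with weights $[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$, and $\|\cdot\|_1$ for the corresponding norm. The archimedean places have total weight $1$, and $\iota_v$ denotes their indicator. For $x\neq0$, the product formula and the definition of the Weil height read
$$\int\log|x|_v\,dv=0,\qquad h(x)=\frac12\int\big|\log|x|_v\big|\,dv.$$
We use freely that $h(xy^{\pm1})\leq h(x)+h(y)$ and $h(x\pm y)\leq h(x)+h(y)+\log2$.

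We quote two deeper results. The first is the uniform bound for small points on a line; see \cite{BS} or \cite[Chapter 4]{BG}.

\begin{lemma}\label{theorem:small}
There is an absolute constant $\epsilon_0>0$ such that, for all nonzero algebraic numbers $p,q$, the equation $px+qy=1$ has $O(1)$ solutions in nonzero algebraic numbers with $h(x)+h(y)\leq\epsilon_0$.
\end{lemma}

The second is the complex Szemer\'edi--Trotter theorem, due to T\'oth \cite{toth}.

\begin{lemma}\label{theorem:ST}
Given $N$ points in $\mathbb C^2$ and $k\geq2$, there are $O(N^2/k^3+N/k)$ lines containing at least $k$ of them. By dyadic summation, these lines account for $O(N^2/k^2+N\log N)$ incidences.
\end{lemma}

\subsection{Reducing to comparable heights}

Let $A,B$ be disjoint and avoid $0$ and $-1$. For $e=(a,b)\in A\times B$ put
$$F(e)=\frac ab,\qquad G(e)=\frac{a+1}{b+1}.$$
None of $F$, $G$ and $F/G$ equals $1$, and $e$ can be recovered from
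\begin{equation}\label{eq:recover}
b=\frac{G-1}{F-G}.
\end{equation}
So $A\times B$ is the edge set of a simple bipartite graph, the \emph{ratio graph}, in which $e$ joins $F(e)$ to $G(e)$. Its vertex classes are $\mathcal F=A/B$ and $\mathcal G=(A+1)/(B+1)$. A \emph{walk} is a sequence of edges, not necessarily distinct, in which consecutive edges share a vertex.

Put $\ell(x)=1+h(x)+h(x+1)$.

\begin{definition}
A pair $A,B$ of disjoint finite sets of algebraic numbers, avoiding $0$ and $-1$, is \textbf{balanced} at height $H$ if $\ell\leq H$ on $A\cup B$ and $\ell\gg H$ on $A$.
\end{definition}

The substitution $x\mapsto-1-x$ preserves $\ell$ and exchanges $F$ with $G$. We call it the \emph{reflection}.

\begin{lemma}\label{theorem:balance}
Let $A,B\subset\mathbb C$ have large size $n$, and put $\Pi=|A/B||(A+1)/(B+1)|$. There is a balanced pair whose two ratio sets are no larger than those of $A,B$, and whose two members have size at most $n$ and $\gg\min(n,n^4/\Pi)$.
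\end{lemma}

\begin{proof}
Pass to disjoint subsets of size at least $n/3$ avoiding $0$ and $-1$. Consider the $\mathbb Q$-algebra generated by $A\cup B$ and the inverses of the nonzero differences of $A\cup B\cup\{0,-1\}$. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$. This is injective on $A\cup B\cup\{0,-1\}$ and does not enlarge ratio sets, so we may assume that all elements are algebraic.

Let $t_A$ be the value of $\ell$ in position $\lceil|A|/3\rceil$ when $A$ is listed in order of increasing $\ell$, and define $t_B$ likewise. Exchanging the sets if necessary, assume that $t_B\leq t_A=t$. The set $B'=\{b\in B:\ell(b)\leq t\}$ has size at least $|B|/3$. Let $C$ be a large absolute constant. If a third of $A$ satisfies $t\leq\ell\leq Ct$, we take these elements together with $B'$.

Otherwise $A^*=\{a\in A:\ell(a)>Ct\}$ has size at least $|A|/3$. By repeatedly deleting vertices of small degree from the ratio graph of $A^*,B'$, we find a nonempty subgraph with degrees $\gg n^2/|\mathcal F|$ and $\gg n^2/|\mathcal G|$ on the two sides. So some edge $e_0=(a_0,b_0)$ begins $\gg n^4/\Pi$ walks $e_0,e_1,e_2$ with $F(e_0)=F(e_1)$ and $G(e_1)=G(e_2)$. Writing $e_i=(a_i,b_i)$, we have
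$$a_2=\mu(\lambda a_0+1)-1,\qquad\lambda=\frac{b_1}{b_0},\quad\mu=\frac{b_2+1}{b_1+1}.$$
The pair $(\lambda,\mu)$ determines the walk, and both entries have height $O(t)$. If two different pairs gave the same $a_2$, then solving for $a_0$ would give $\ell(a_0)=O(t)$, which is false for large $C$. Thus the elements $a_2$ are distinct. They satisfy $\ell(a_2)=\ell(a_0)+O(t)$, so together with $B'$ they form a balanced pair at height $2\ell(a_0)$.
\end{proof}

\subsection{A distance on the multiplicative group}

Fix a balanced pair in a number field $\mathbb K$. Expectations involving $a,b,F,G$ refer to a uniformly random edge. For $\rho\in\mathbb K^\times$ and a place $v$, choose $\rho^*\in\{\rho,1/\rho\}$ with $|\rho^*|_v\leq1$, and put
$$U_v(\rho)=-\log|1-\rho^*|_v=\log\max(1,|\rho|_v)-\log|1-\rho|_v.$$
This measures how close $\rho$ is to $1$. We have $U_v\geq-\iota_v\log2$, and $\int U_v(\rho)\,dv=h(\rho)$ for $\rho\neq1$. Writing $x^+=\max(x,0)$, set
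$$u_v(x)=\big|\log|x|_v\big|+\big|\log|x+1|_v\big|+\iota_v,\qquad w_v=\E\big(U_v(F)^++u_v(a)+u_v(b)\big).$$
Then $w$ has finite support and $\|w\|_1\ll H$.

Given $0<\delta<1$, we truncate $U_v$ at the level $T_v=w_v/\delta$ by defining
$$K_v(\rho)=\begin{cases}\min(U_v(\rho),T_v)&\text{if }\iota_v=0,\\-\log|1-(1-e^{-T_v})\rho^*|_v&\text{if }\iota_v=1.\end{cases}$$
In the first case $K_v$ is the integral, over $0<r<T_v$, of the indicators of the subgroups $\{U_v>r\}$. In the second case
$$K_v(e^{x+iy})=\sum_{m\geq1}\frac{(1-e^{-T_v})^m}{m}e^{-m|x|}\cos my.$$
So $K_v$ is a positive definite function on $\mathbb K^\times$, with $|K_v|\leq K_v(1)=T_v$. Moreover, decreasing $\delta$ adds a positive definite function to $K_v$. Put
$$\psi_v(\rho)=\tfrac12\big|\log|\rho|_v\big|-K_v(\rho),\qquad\psi(\rho)=\int\psi_v(\rho)\,dv.$$
The distance between two reals is the squared $L^2$ distance between the indicators of the corresponding half-lines. Hence there are maps $\Phi_v$ into real Hilbert spaces with $\Phi_v(1)=0$ and $\|\Phi_v(x)-\Phi_v(y)\|^2=\psi_v(x/y)-\psi_v(1)$. Their weighted direct sum $\Phi$ satisfies
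\begin{equation}\label{eq:embed}
\|\Phi(x)-\Phi(y)\|^2=\psi(x/y)-\psi(1),\qquad\|\Phi(x)\|^2\ll h(x)+H/\delta.
\end{equation}
For real coefficients with $\sum c_i=0$ we have
\begin{equation}\label{eq:monotone}
\Big\|\sum_ic_i\Phi(x_i)\Big\|^2=-\frac12\sum_{i,k}c_ic_k\psi(x_i/x_k),
\end{equation}
so this norm can only grow when $\delta$ decreases.

Let $R_v=U_v-K_v$ be the part removed by truncation. By the product formula, $\psi(\rho)=\int R_v(\rho)\,dv$ for $\rho\neq1$. The next lemma says that $R$ is almost constant along a walk.

\begin{lemma}\label{theorem:walk}
There is a function $\Delta=\Delta_\delta\geq0$ on the edges, with $\E\Delta\ll\delta^{1/2}H$, such that the following hold.

(i) For each edge $e$, the functions $R(F)$, $R(G)$ and $R(F/G)$ differ by $O(\Delta(e))$ in the norm $\|\cdot\|_1$. In particular $\psi(F)$, $\psi(G)$ and $\psi(F/G)$ differ by $O(\Delta(e))$.

(ii) If $e_0,\ldots,e_k$ is a walk, and $\rho\neq\rho'$ are vertices of $e_0$ and $e_k$ in the same vertex class, then
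$$\psi(\rho/\rho')\geq\psi(\rho)-O\Big(\sum_i\Delta(e_i)\Big).$$
\end{lemma}

\begin{proof}
Fix $v$ and omit it from the notation. Adding $\log|a-b|$ to $U(F)$, $U(G)$ and $U(F/G)$ gives the logarithms of
$$\max(|a|,|b|),\qquad\max(|a+1|,|b+1|),\qquad\max(|a(b+1)|,|b(a+1)|).$$
Each logarithm equals $(\log|a|)^++O(u(b))$, and also $(\log|b|)^++O(u(a))$. So the three values of $U$ differ by $O(M)$, where $M=\min(u(a),u(b))$. By Markov's inequality, the event $\Omega$ that one of them exceeds $T/2$ has probability $O(\delta)$. Since $a$ and $b$ are independent,
$$\E(M1_\Omega)\leq\int_0^\infty\big(\PP(\Omega)\,\PP(u(a)>r)\,\PP(u(b)>r)\big)^{1/2}dr\ll\delta^{1/2}w.$$

Put $\Lambda(\rho)=(U(\rho)-T)^+$ and $\Theta(\rho)=\iota\min(1,e^{U(\rho)-T})$, and define
$$\Delta(e)=\|\Lambda(F)-\Lambda(G)\|_1+\|\Lambda(F)-\Lambda(F/G)\|_1+\sum_{\rho\in\{F,G,F/G\}}\|\Theta(\rho)\|_1+\delta.$$
At each place the differences in the first two terms are $O(M1_\Omega)$. At an archimedean place $T\geq1/\delta$, so $\E\Theta(\rho)\leq\PP(\Omega)+e^{-T/2}\ll\delta$. Thus $\E\Delta\ll\delta^{1/2}H$.

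At a non-archimedean place $R=\Lambda$. At an archimedean place
$$R(\rho)=\log\Big|1-e^{-T}+\frac{e^{-T}}{1-\rho^*}\Big|,$$
and $1/(1-\rho^*)$ has positive real part. The modulus therefore lies between $\max(1-e^{-T},e^{U-T})$ and $1+e^{U-T}$. So in all cases
\begin{equation}\label{eq:RL}
\Lambda(\rho)-O(\delta\iota)\leq R(\rho)\leq\Lambda(\rho)+\Theta(\rho)\qquad(\rho\neq1),
\end{equation}
which proves (i).

For (ii), the triangle inequality gives $U(\rho/\rho')\geq\min(U(\rho),U(\rho'))-\iota\log8$. Hence
$$\Lambda(\rho/\rho')\geq\Lambda(\rho)-|\Lambda(\rho)-\Lambda(\rho')|-3\Theta(\rho).$$
Following the walk shows that $\|\Lambda(\rho)-\Lambda(\rho')\|_1\leq\sum_i\Delta(e_i)$. Now integrate and apply (\ref{eq:RL}).
\end{proof}

\section{The sharp inequality}\label{section:sharp}

The proof of Theorem \ref{theorem:sharp} has two parts. We first show that the end of a short random walk retains a great deal of information about the starting edge. We then check that this is impossible when the ratio sets are too small.

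\subsection{Random walks remember their starting edge}

Let $e_0=(a,b)$ be a uniformly random edge. Choose $e_1$ uniformly among the edges at $F(e_0)$, and then $e_2$ uniformly among the edges at $G(e_1)$. Each $e_i$ is uniformly distributed. Put $W=F(e_2)$.

We write $\PP(b\mid a,W)$ for the conditional probability of the observed value of $b$, and similarly for other variables. Consider the collision probabilities $\E\,\PP(b\mid a,W)$ and $\E\,\PP(a\mid b,W)$, and the same two quantities for the reflected pair. Let $\beta(A,B)$ be the largest of these four numbers.

\begin{proposition}\label{theorem:collision}
There is no sequence of balanced pairs with $|A|\to\infty$ and $\beta(A,B)\to0$.
\end{proposition}

\begin{proof}
Suppose there is one. Limits are taken along the sequence with $\delta$ fixed, and primes denote independent copies.

\emph{Step 1: $W$ says little about $\Phi(a)$ and $\Phi(b)$.} Resample the whole walk conditionally on $(a,W)$, obtaining $\tilde e_0=(a,\tilde b)$, $\tilde e_1$ and $\tilde e_2$. Then $e_0,e_1,e_2,\tilde e_2,\tilde e_1,\tilde e_0$ is a walk of uniformly distributed edges from $a/b$ to $a/\tilde b$. When $b\neq\tilde b$ we apply Lemma \ref{theorem:walk}(ii). The event $b=\tilde b$ has probability $o(1)$, and both $\psi(1)$ and $\psi(F)$ are $O(H/\delta)$. So eventually
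\begin{equation}\label{eq:mumford}
\E\psi(b/\tilde b)\geq\E\psi(F)-O(\delta^{1/2}H).
\end{equation}
The same holds for $a/\tilde a$, where $\tilde a$ is resampled conditionally on $(b,W)$. Put
$$V(\delta)=\E\big\|\E(\Phi(b)\mid a,W)-\E\Phi(b)\big\|^2+\E\big\|\E(\Phi(a)\mid b,W)-\E\Phi(a)\big\|^2.$$
As $a$ and $b$ are independent, expanding the squares in (\ref{eq:embed}) gives
$$2\E\psi(a/b)-\E\psi(a/\tilde a)-\E\psi(b/\tilde b)=2V(\delta)+2\|\E\Phi(a)-\E\Phi(b)\|^2.$$
Thus eventually $V(\delta)\ll\delta^{1/2}H$. By (\ref{eq:monotone}) we have $V(\delta)\leq V(\delta_1)$ for every $\delta_1<\delta$, so in fact
\begin{equation}\label{eq:variance}
V(\delta)=o(H).
\end{equation}
Conditioning reduces variance, so (\ref{eq:mumford}) also gives
\begin{equation}\label{eq:self}
\E\psi(a/a'),\ \E\psi(b/b')\ \geq\ \E\psi(F)-O(\delta^{1/2}H).
\end{equation}

\emph{Step 2: $F$ and $G$ look independent.} We have
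$$\psi(F(e_1)/W)=\psi(1)+\|\Phi(b)-\Phi(a/W)\|^2.$$
By (\ref{eq:embed}), (\ref{eq:variance}) and Cauchy--Schwarz, replacing $b$ by $b'$ changes the expectation of this by $O((V(\delta)H/\delta)^{1/2})=o(H)$. The new expression equals $\psi(1)+\|\Phi(a)-\Phi(b'W)\|^2$, and in the same way we may replace $a$ by $a'$. Therefore
$$\E\psi(F'/F)-\E\psi(F(e_1)/F(e_2))=o(H).$$
The edges $e_1,e_2$ are conditionally independent given their common $G$-vertex. So the left side equals $2\E\|\E(\Phi(F)\mid G)-\E\Phi(F)\|^2$. One more use of Cauchy--Schwarz, followed by Lemma \ref{theorem:walk}(i), gives
\begin{equation}\label{eq:indep}
\E\psi(F'/G)=\E\psi(F/G)+o(H)=\E\psi(F)+O(\delta^{1/2}H).
\end{equation}

\emph{Step 3: ratios within $A$ have small height.} For independent $P,Q$, formula (\ref{eq:monotone}) gives $2\E\psi(P/Q)\geq\E\psi(P/P')+\E\psi(Q/Q')$. Apply this with $P=a'/G$ and $Q=b'$, and compare with (\ref{eq:self}) and (\ref{eq:indep}). We obtain
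$$\E\psi(\rho\tau)\leq\E\psi(\rho)+O(\delta^{1/2}H),$$
where $\rho,\tau$ are independent and are distributed as $a/a'$ and $G/G'$. Positive definiteness and Cauchy--Schwarz give $\E K_v(\rho\tau)\leq\E K_v(\rho)$. Since $\delta$ is arbitrary, it follows that
$$\E h(\rho\tau)\leq\E h(\rho)+o(H).$$

Let $X_v$ and $Y_v$ be independent, and distributed as $\log|a/a'|_v$ and $\log|(a+1)/(a'+1)|_v$. The variable $\log|\tau|_v$ is distributed as $Y_v$ plus an independent variable of mean zero. So Jensen's inequality gives
$$\int\E\big(|X_v+Y_v|-|X_v|\big)dv\leq o(H).$$
Both variables are symmetric, so the integrand equals $\E(|Y_v|-|X_v|)^+$. The reflected pair satisfies the same hypothesis, and gives the same bound with $X_v$ and $Y_v$ exchanged. Thus $d_v=\E\big||X_v|-|Y_v|\big|$ satisfies $\|d\|_1=o(H)$.

Any two copies of $|X_v|$, however they are coupled, differ in mean by at most $2d_v$, as one sees by comparing both with an independent $|Y_v|$. Now take three independent copies of $\log|a|_v$. Their three distances are $r_1\leq r_2\leq r_1+r_2$, and the pairwise differences of these distances add up to $2r_2\geq r_1+r_2$. Hence $\E|X_v|\leq6d_v$ and $\E|Y_v|\leq7d_v$. We conclude that
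\begin{equation}\label{eq:tiny}
\E\big(h(\lambda)+h(\mu)\big)=o(H),\qquad\text{where }\lambda=\frac a{a'},\quad\mu=\frac{a+1}{a'+1}.
\end{equation}

\emph{Step 4: the contradiction.} If $a\neq a'$ then $a'=(\mu-1)/(\lambda-\mu)$, so $H\ll\ell(a')\ll1+h(\lambda)+h(\mu)$. By (\ref{eq:tiny}), $H$ is bounded, and the expectation in (\ref{eq:tiny}) tends to zero. So for some $a'$, at least half of the $a\in A$ satisfy $h(\lambda)+h(\mu)\leq\epsilon_0$. These give distinct solutions of $(a'+1)\mu-a'\lambda=1$, contrary to Lemma \ref{theorem:small}.
\end{proof}

\subsection{Proving Theorem \ref{theorem:sharp}}

If the theorem fails, Lemma \ref{theorem:balance} gives a sequence of balanced pairs with $|A|,|B|\gg n\to\infty$ and $|\mathcal F||\mathcal G|=o(n^3)$. Put $G_1=G(e_1)$. Given $G_1$, the variable $W$ is independent of $e_0$. So by convexity
$$\E\,\PP(b\mid a,W)\leq\E\,\PP(b\mid a,W,G_1)=\E\,\PP(b\mid a,G_1).$$
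Fix $\eta>0$. With probability at least $1-2\eta$ we have both
$$\deg F(e_0)\geq\frac{\eta|A||B|}{|\mathcal F|}\qquad\text{and}\qquad\PP(a,G_1)\geq\frac{\eta}{|A||\mathcal G|}.$$
Since $\PP(a,b,G_1)=1/(|A||B|\deg F(e_0))$, on this event
$$\PP(b\mid a,G_1)\leq\frac{|\mathcal F||\mathcal G|}{\eta^2|A||B|^2}=o(1).$$
Thus $\E\,\PP(b\mid a,W)\to0$. The other three collision probabilities are treated identically, and we contradict Proposition \ref{theorem:collision}. \qed

\section{Passing the exponent $3/2$}\label{section:stable}

Suppose that Theorem \ref{theorem:stable} fails for some $\alpha$. Then there are examples with $n\to\infty$ in which both ratio sets have size at most $n^{2-\alpha}$, and the product of their sizes is at most $n^{3+o(1)}$. Passing to a subsequence and applying Lemma \ref{theorem:balance}, we obtain balanced pairs with
\begin{equation}\label{eq:critical}
n/L\leq|A|,|B|\leq n,\qquad|\mathcal F|\leq Ln^{2-s},\qquad|\mathcal G|\leq Ln^{2-t}.
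\end{equation}
Here $s,t>0$ are fixed, $s+t=1$, and $\log n\leq L\leq n^{o(1)}$. In this section $n$ is always large, and $X\lesssim Y$ means $X\leq L^CY$ for some $C$ independent of $n$.

Section \ref{section:blocks} shows that much of the ratio graph splits into dense blocks. Sections \ref{section:clusters} and \ref{section:entropy} show that neighbouring edges in a block often differ by multipliers of small height. Section \ref{section:end} turns this into a contradiction with the Szemer\'edi--Trotter theorem.

By Proposition \ref{theorem:collision}, along a subsequence one of the four collision probabilities is at least a constant $\beta>0$. After reflecting if necessary, it is one of the two involving $W=F(e_2)$.

\subsection{Finding dense blocks}\label{section:blocks}

A \emph{block} is a subgraph with $\lceil n^s/L^5\rceil$ vertices in $\mathcal G$, each of degree $\lceil n^t/L^5\rceil$, and at most $L^4n^t$ vertices in $\mathcal F$.

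\begin{lemma}\label{theorem:blocks}
There are edge-disjoint blocks covering a proportion at least $\beta/12$ of the edges.
\end{lemma}

\begin{proof}
Say $\E\,\PP(b\mid a,W)\geq\beta$; the other case is the same. Let $q(f,f')$ be the probability that $F(e_2)=f'$ given $F(e_1)=f$, so that $q(a/b,W)=|A||B|\,\PP(a,b,W)$. With probability at least $\beta/2-1/L$ we have $\PP(b\mid a,W)\geq\beta/2$ and $\PP(a,W)\geq1/(L|A||\mathcal F|)$. By (\ref{eq:critical}), we then have $q(a/b,W)\geq n^{-t}/L^4$. So the sets
$$\mathcal C(f)=\{f':q(f,f')\geq n^{-t}/L^4\}$$
have size at most $L^4n^t$, and $F(e_2)\in\mathcal C(F(e_1))$ with probability at least $\beta/3$. Also, by (\ref{eq:critical}), with probability $1-o(1)$ the two vertices of $e_1$ have degrees at least $n^s/L^4$ and $n^t/L^4$ respectively.

Suppose the blocks found so far cover less than $\beta/12$ of the edges. Then with probability at least $\beta/5$, both of these events occur and $e_2$ is uncovered. Fix a value $f$ of $F(e_1)$ for which the conditional probability is at least $\beta/5$. At least $\beta n^s/(10L^4)$ neighbours of $f$ each have at least $\beta n^t/(10L^4)$ uncovered edges into $\mathcal C(f)$. These edges contain a new block.
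\end{proof}

\subsection{Averages over clusters}\label{section:clusters}

For a set $\mathcal K$ of edges, let $m_{\mathcal K}(v)$ be the average of $\log|b|_v$ over $(a,b)\in\mathcal K$. For $e=(a,b)\in\mathcal K$ write
$$X_e(v)=\log|b|_v-m_{\mathcal K}(v).$$

\begin{lemma}\label{theorem:clusters}
For every $\epsilon>0$ there is an integer $j$ such that the following holds. We can retain a proportion at least $\beta/24$ of the edges, all lying in blocks, and give them labels, using $\lesssim1$ labels in each block. Call the set of retained edges with a given block, label and $F$-vertex a \textbf{cluster}. Then every cluster $\mathcal K$ has $\gtrsim n^s$ edges, and for every function $\chi$ on the places with $|\chi|\leq1$,
\begin{equation}\label{eq:list}
\#\Big\{e\in\mathcal K:\int\chi X_e\,dv>\epsilon H\Big\}<j.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\delta_0$ small in terms of $\epsilon$ and $\beta$, then $\delta_1$ much smaller, and put $j=\lceil\delta_1^{-2}\rceil$. Call $e$ good if $\Delta_\delta(e)\leq\delta^{1/4}H$ for both $\delta=\delta_0$ and $\delta=\delta_1$. By Markov's inequality we may assume that at most $\beta/100$ of the edges are bad. In each block, discard the bad edges and the $G$-vertices at which most edges are bad. This loses at most $\beta/50$ of the edges.

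Select each $F$-vertex of a block independently with probability $L^7/n^t$. Each remaining $G$-vertex has at least $L^2/2$ selected neighbours on average. By Chernoff's inequality, there is a selection of $\lesssim1$ vertices for which every remaining $G$-vertex has at least $j$ selected neighbours. Label all edges at such a vertex by one set of $j$ selected neighbours. There are $\lesssim n$ blocks and $\lesssim n^t$ clusters in each. So for a suitable $C$ we may discard all clusters with fewer than $n^s/L^C$ edges, at the cost of a proportion $o(1)$ of the edges.

Fix a cluster $\mathcal K$ with $F$-vertex $f$ and label $\{f_1,\ldots,f_j\}$, and identify its edges with their $G$-vertices $g$. First take $\delta=\delta_1$. Put $\eta=\delta_1^{1/4}$ and $D=\|\Phi(f)\|^2\ll H/\delta_1$. All the edges $fg$ and $f_ig$ are good, so Lemma \ref{theorem:walk} gives
\begin{align*}
\|\Phi(g)-\Phi(f_i)\|^2&\leq D+O(\eta H),\\
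\|\Phi(f_i)-\Phi(f_k)\|^2,\ \|\Phi(g)-\Phi(g')\|^2&\geq D-O(\eta H)\qquad(i\neq k,\ g\neq g').
\end{align*}
Let $p$ be the average of the $\Phi(f_i)$. Then
$$\|\Phi(g)-p\|^2=\frac1j\sum_i\|\Phi(g)-\Phi(f_i)\|^2-\frac1{2j^2}\sum_{i,k}\|\Phi(f_i)-\Phi(f_k)\|^2\leq\frac D2+O(\eta H).$$
It follows that $\langle\Phi(g)-p,\Phi(g')-p\rangle\leq O(\eta H)$ for $g\neq g'$. So for any $\mathcal S\subseteq\mathcal K$ with $|\mathcal S|\geq j$, the average $\E_{\mathcal S}\Phi(g)$ lies at squared distance $O(\eta H)$ from $p$. In particular
\begin{equation}\label{eq:centroid}
\|\E_{\mathcal S}\Phi(g)-\E_{\mathcal K}\Phi(g)\|^2\ll\eta H.
\end{equation}

From now on take $\delta=\delta_0$. By (\ref{eq:monotone}), the bound (\ref{eq:centroid}) still holds. We have $\log|1-\rho|_v=\frac12\log|\rho|_v+\psi_v(\rho)-R_v(\rho)$, so (\ref{eq:recover}) gives
\begin{align*}
\log|b|_v&=\psi_v(g)-\psi_v(f/g)-\tfrac12\log|f|_v+R_v(f/g)-R_v(g)\\
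&=2\langle\Phi_v(g),\Phi_v(f)\rangle-\|\Phi_v(f)\|^2-\tfrac12\log|f|_v+R_v(f/g)-R_v(g).
\end{align*}
Subtract the average over $\mathcal K$ from the average over $\mathcal S$. By Cauchy--Schwarz, (\ref{eq:centroid}) and Lemma \ref{theorem:walk}(i),
$$\|\E_{\mathcal S}X_e\|_1\ll(\eta/\delta_0)^{1/2}H+\delta_0^{1/4}H.$$
Our choice of parameters makes this at most $\epsilon H$. If (\ref{eq:list}) failed, the set counted there would be a choice of $\mathcal S$ violating this bound.
\end{proof}

\subsection{Multipliers of small height}\label{section:entropy}

By (\ref{eq:list}), an edge with $X_e$ large can be almost recovered from its $F$-vertex and a very noisy observation of $b$. The next lemma shows that a suitable noisy observation carries too little information for this. We write $\mathbf H$ for Shannon entropy and $\mathbf I$ for mutual information.

\begin{lemma}\label{theorem:entropy}
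Let $e=(a,b)$ be a uniformly random edge. Let $S_k$ and $S_k'$ each be a product of $k$ copies of $F$, all independent of each other and of $e$, and put $Z_k=(aS_k,S_k'/b)$. For every $m\geq1$ there is $1\leq k\leq2^m$ with
$$\mathbf I(e;Z_k\mid F)\leq\frac{2\log n}m.$$
\end{lemma}

\begin{proof}
Put $\kappa_k=\mathbf I(e;Z_k)=\mathbf I(a;aS_k)+\mathbf I(b;S_k/b)$, so that $0\leq\kappa_k\leq2\log n$. Multiplying the two entries of $Z_k$ and using the data processing inequality, we get
\begin{align*}
\mathbf I(F;Z_k)&\geq\mathbf H(aS_{2k}/b)-\mathbf H(S_{2k})\\
&=\mathbf I(a;aS_{2k})+\mathbf I(b;aS_{2k}/b)\geq\kappa_{2k+1}.
\end{align*}
In the last step we multiplied the first observation by a further copy of $F$, and the second by a further copy of $1/b$. So $\mathbf I(e;Z_k\mid F)\leq\kappa_k-\kappa_{2k+1}$. Now sum over $k=2^i-1$ for $1\leq i\leq m$.
\end{proof}

\begin{corollary}\label{theorem:pieces}
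Fix $0<\gamma<1$. There are $\gtrsim n$ edge-disjoint subgraphs, called \textbf{pieces}, each contained in a block and having $\gtrsim n$ edges, with the following property. If two edges $(a,b)$ and $(a',b')$ of a piece share their $F$-vertex, then $h(b/b')\leq\gamma H$.
\end{corollary}

\begin{proof}
Fix an integer $m>400/(\beta s)$, and take $k$ and $Z=Z_k$ from Lemma \ref{theorem:entropy}. Apply Lemma \ref{theorem:clusters} with $\epsilon$ a sufficiently small multiple of $\gamma^2/2^m$. For a real $y$, let $\chi_v(y)$ be the point of $[-1,1]$ nearest to $y/(8kw_v)$. Places with $w_v=0$ can be ignored, since every $X_e$ vanishes there.

Given $F$ and $Z$, form a list consisting of all edges $e'$, in all clusters $\mathcal K$ at the vertex $F$, such that
$$\int X_{e'}(v)\,\chi_v\big(\log|b/S_k'|_v-m_{\mathcal K}(v)\big)dv>\epsilon H.$$
By (\ref{eq:list}), the list contains a proportion at most $\pi$ of the edges at $F$, where $\pi=n^{-s+o(1)}$. Compare the law of $(e,Z)$ with the law obtained by resampling $e$ given $F$. Their relative entropy is $\mathbf I(e;Z\mid F)$, so data processing gives
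$$\mathbf I(e;Z\mid F)\geq\PP(e\text{ is listed})\log(1/\pi)-\log2.$$
Therefore
\begin{equation}\label{eq:listed}
\PP(e\text{ is listed})\leq\frac2{ms}+o(1).
\end{equation}

Now fix an edge $e$ in a cluster with $\|X_e\|_1>\gamma H$, and write $\sigma_v=\log|S_k'|_v$. Since $\E|\sigma_v|\leq kw_v$, each place satisfies $|\sigma_v|\leq4kw_v$ with probability at least $3/4$. So with probability at least $1/2$, these places carry at least half of $\|X_e\|_1$. At such a place, for any $0<r\leq1/2$,
$$X_e\big(\chi_v(X_e-\sigma_v)-\chi_v(-\sigma_v)\big)\geq|X_e|\min\Big(\frac{|X_e|}{8kw_v},\frac12\Big)\geq r|X_e|-8r^2kw_v.$$
At the other places the left side is nonnegative. Take $r$ to be a small multiple of $\gamma/k$. The integral of the left side is then $\gg\gamma^2H/k$, so it exceeds $2\epsilon H$. In this event $e$ is listed, unless $\int X_e\chi_v(-\sigma_v)\,dv<-\epsilon H$. For each value of $S_k'$, the bound (\ref{eq:list}) shows that fewer than $j$ edges of each cluster are exceptional in this sense. As a random edge is independent of $S_k'$, it is exceptional with probability $o(1)$.

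Comparing with (\ref{eq:listed}), we see that the retained edges with $\|X_e\|_1>\gamma H$ form a proportion at most $\beta/100+o(1)$ of all edges. Discard them. Any two remaining edges of a cluster satisfy $h(b/b')=\frac12\|X_e-X_{e'}\|_1\leq\gamma H$. Finally, group the $\gtrsim n^2$ remaining edges by block and label. There are $\lesssim n$ groups, each of size $\lesssim n$, so $\gtrsim n$ of them have size $\gtrsim n$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{theorem:stable}}\label{section:end}

Apply Corollary \ref{theorem:pieces} with a sufficiently small absolute constant $\gamma$. We first describe each piece by affine maps of small height. Give an edge the coordinates $x=1/(F-1)$ and $z=1/(G-1)$, so that
$$a=\frac{x+1}{z-x},\qquad b=\frac x{z-x}.$$
If $(x,z)$ and $(x,z')$ lie in the same piece, then $(z'-x)/(z-x)$ has height at most $\gamma H$.

In a piece, $\gtrsim n$ edges are at $F$-vertices of degree $\gtrsim n^s$, and there are $\lesssim n^s$ vertices on the other side. By averaging, there are distinct $z_1,z_2,z_3$ whose common neighbours $x$ carry $\gtrsim n$ edges of the piece. Keep only these edges. There are $\gtrsim n^t$ such $x$, and each gives a different solution
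$$\lambda_2=\frac{z_2-x}{z_1-x},\quad\lambda_3=\frac{z_3-x}{z_1-x}\qquad\text{of}\qquad(z_3-z_1)\lambda_2-(z_2-z_1)\lambda_3=z_3-z_2.$$
By Lemma \ref{theorem:small} we must have $2\gamma H>\epsilon_0$. So absolute constants can be absorbed into $O(\gamma H)$.

For an edge $e=(x,z)$ of the piece, put
$$\xi=\frac{x-z_1}{z_2-z_1},\qquad\zeta=\frac{z-z_1}{z_2-z_1},\qquad\omega_e(y)=\frac{y+\xi}{\zeta-\xi}.$$
Since $\xi=1/(1-\lambda_2)$ and $\zeta-\xi=-\xi(z-x)/(z_1-x)$, the coefficients of $\omega_e$ have height $O(\gamma H)$. Moreover
$$a=\omega_e(\theta),\qquad b=\omega_e(\theta^*),\qquad\text{where }\theta=\frac{z_1+1}{z_2-z_1},\quad\theta^*=\frac{z_1}{z_2-z_1}$$
depend only on the piece.

Consider a composition of at most ten maps $\omega_e^{\pm1}$, taken from any pieces. If it is not the identity, then any fixed point has $\ell=O(\gamma H)$. Since $\ell\gg H$ on $A$ and $\gamma$ is small,
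\begin{equation}\label{eq:free}
\text{such a composition fixes an element of $A$ only if it is the identity.}
\end{equation}
In particular, different edges of a piece have different first entries $a$. So we may greedily choose $\lesssim1$ pieces $P_1,P_2,\ldots$ such that the set $A_0$ of their first entries contains at least half of the first entries of every piece.

\emph{There are many popular maps.} There are $\gtrsim n^3$ pairs of edges $e=(a,b)$, $e'=(a',b')$ which lie in a common piece and have $a,a'\in A_0$. The map $\varphi=\omega_{e'}\omega_e^{-1}$ sends $a$ to $a'$ and $b$ to $b'$. By (\ref{eq:free}), it is determined by $(a,a')$. Let $\nu(\varphi)$ be the number of pairs $(a,a')$ which give rise to $\varphi$. Then
$$\nu(\varphi)\leq n,\qquad\sum_\varphi\nu(\varphi)\leq n^2,\qquad\sum_\varphi\nu(\varphi)\,|B\cap\varphi^{-1}(B)|\gtrsim n^3.$$
So the maps with $|B\cap\varphi^{-1}(B)|\gtrsim n$ have total weight $\sum\nu(\varphi)\gtrsim n^2$. Lemma \ref{theorem:ST}, applied to their graphs and the point set $B\times B$, shows that there are $\lesssim n$ of them. Hence there are $\gtrsim n$ maps $\varphi$ with $\nu(\varphi)\gtrsim n$. Call these maps popular.

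\emph{There are few popular maps.} For a popular $\varphi$ there are indices $i,i'$, and $\gtrsim n$ edges $e\in P_i$, such that $\varphi\omega_e(\theta_i)=\omega_{e'}(\theta_{i'})$ for some $e'\in P_{i'}$. Here $\theta_i$ is the point $\theta$ belonging to $P_i$. The map $\tau=\omega_{e'}^{-1}\varphi\omega_e$ sends $\theta_i$ to $\theta_{i'}$. If $\tau'$ is any other map arising in this way for the same $i,i'$, then $\omega_e\tau^{-1}\tau'\omega_e^{-1}$ fixes $\omega_e(\theta_i)\in A$. So by (\ref{eq:free}), $\tau$ depends only on $i$ and $i'$.

Fix $i,i'$, and evaluate the identity $\tau\omega_e^{-1}\varphi^{-1}=\omega_{e'}^{-1}$ at $0$. Writing $y=\varphi^{-1}(0)$, and $(\xi',\zeta')$ for the coordinates of $e'$, we get
$$y\zeta-(y+1)\xi=\tau^{-1}(-\xi').$$
The right side takes $\lesssim n^t$ values. So, among the $\lesssim n$ points $(\xi,\zeta)$ of $P_i$, there are $\gtrsim n$ which lie on lines of one direction containing $\gtrsim n^s$ points each. Different values of $y$ give different directions. By Lemma \ref{theorem:ST}, all lines containing $\gtrsim n^s$ points account for $\lesssim n^{2-2s}+n$ incidences. Thus there are $\lesssim n^{1-2s}+1$ possible values of $\varphi^{-1}(0)$.

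Evaluating at $-1$ instead replaces $\xi'$ by $\zeta'$, and shows in the same way that there are $\lesssim n^{1-2t}+1$ possible values of $\varphi^{-1}(-1)$. An affine map is determined by two values, and there are $\lesssim1$ choices of $i,i'$. Comparing our two counts of the popular maps gives
$$n\lesssim(n^{1-2s}+1)(n^{1-2t}+1)\lesssim n^{|s-t|}.$$
Since $|s-t|<1$, this is a contradiction. \qed

\end{document}
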